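# Unavoidable minors of highly connected matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Geelen, Gerards and Whittle that every sufficiently highly connected matroid, or its dual, has a minor isomorphic to $U_{s,2s}$, $M(K_s)$ or $B(K_s)$. No representability is assumed. More strongly, a matroid of positive rank with none of these minors, nor their duals, has a cocircuit of bounded rank. This also proves the conjectures of Davies, Hatzel, Knauer, McCarty and Ueckerdt on cosimple matroids of large girth. The proof applies the exponentially weighted covers of Geelen and Nelson to round flats, and combines them with a new closure lemma.

## 1. Introduction

Matroids are finite, and we follow the terminology of Oxley [11]. We write $B(G)$ for the bicircular matroid of a graph $G$. For $s\ge2$, let $\mathcal E_s$ be the class of matroids with no minor isomorphic to $U_{s,2s}$, $M(K_s)$ or $B(K_s)$.

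A matroid $M$ is *vertically $k$-connected* if, in every partition $(X,Y)$ of $E(M)$ with $r(X)+r(Y)-r(M)<k-1$, one of the two sets is spanning. Mader [9] proved that every sufficiently connected graph has a $K_s$-minor. Geelen, Gerards and Whittle [3] conjectured an extension to all matroids: if $M$ is sufficiently highly connected, then $M\notin\mathcal E_s$ or $M^*\notin\mathcal E_s$. See also [6, Conjecture 1.5].

### Previous results

To our knowledge, the best previous results are the following.

* Geelen and Kabell [4] proved the conjecture for matroids of large rank that are vertically $k$-connected for *every* $k$. This is Theorem 2.1 below.
* For matroids representable over a fixed finite field, the conjecture was announced in [3, Theorem 3.2] as part of the matroid minors structure theory. That case also follows from a theorem of Davies, Hatzel, Knauer, McCarty and Ueckerdt [1]: a cosimple $\mathrm{GF}(q)$-representable matroid of large girth has an $M(K_t)$- or $M(K_t)^*$-minor. They left the non-representable version open, even when both $U_{2,t+2}$ and $U_{t,t+2}$ are excluded.
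* Geelen and Whittle [7] proved that simple matroids with no $U_{2,\ell}$- or $M(K_s)$-minor have size linear in their rank. When long lines are allowed, Geelen and Nelson [5] (see also [10]) showed that the members of $\mathcal E_s$ can be covered by *polynomially* many sets of bounded rank.

### New results

**Theorem 1.1.** *For every $s\ge2$ there is an integer $c$ such that, if $M,M^*\in\mathcal E_s$ and $r(M)\ge1$, then $M$ has a cocircuit of rank at most $c$.*

**Corollary 1.2 (the Geelen–Gerards–Whittle conjecture).** *For every $s\ge2$ there is an integer $k$ with the following property. If $M$ is vertically $k$-connected with rank at least $k$, or is $k$-connected with at least $2k$ elements, then $M$ or $M^*$ has a minor isomorphic to $U_{s,2s}$, $M(K_s)$ or $B(K_s)$.*

The statement in [6] pairs vertical connectivity with the condition $|E(M)|\ge2k$. With the definition above, a rank condition has to be understood there, since otherwise $U_{2,2k}$ is a trivial exception.

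**Corollary 1.3.** *For every $t\ge1$ there is an integer $g$ such that every nonempty cosimple matroid of girth at least $g$ has a minor isomorphic to $U_{t,t+2}$, $M(K_t)$, $M(K_t)^*$ or $B(K_t)$.*

This is Conjecture 8 of [1], and it implies Conjectures 6 and 7 of that paper. We derive these results from two bounds that need no assumption on the dual.

**Theorem 1.4.** *For every $s\ge2$ there is an integer $c$ such that the following hold for all $M\in\mathcal E_s$.*

1. *If $r(M)\ge1$, then $E(M)$ is the union of at most $c\,r(M)$ flats of rank at most $c$.*
2. *If $r(M^*)\ge1$, then $M$ has a circuit of size at most $c\,|E(M)|/r(M^*)$.*

### Method

The key idea of [5] is to measure density by a cover in which a flat of rank $j$ costs $d^j$. The members of an optimal cover are "thick", and few of them fit in any flat of bounded rank. One can therefore count them as if they were points, and study how they collapse under contraction.

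We apply this idea to the family of round sets, which are the $3$-thick sets of [5]. In a matroid of large extremal weight, contracting any element causes many separate collapses. A closure lemma (Section 3) turns these collapses into a bootstrap percolation rule. That rule forces a flat of small rank to contain most of a basis, which is impossible (Section 4). A sampling argument then produces short circuits (Section 5).

Theorem 2.1 is the only non-elementary result used in proving the four statements above.

## 2. Round sets and their weighted cover

We write $X+x$ for $X\cup\{x\}$, and put $\sqcap(X,Y)=r(X)+r(Y)-r(X\cup Y)$. In Sections 2–5 we **keep contracted elements as loops**. Thus the flats of $M/Z$ are exactly the flats of $M$ containing $Z$.

A set is *round* if, whenever it is contained in the union of two flats, it is contained in one of them. A matroid is round if its ground set is round, or equivalently if it has no two disjoint cocircuits. A set $X$ is round in $M$ if and only if $M|X$ is round. The following facts are immediate from the definition.

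* **(R1)** If $X$ is round in $M$, then so is $\mathrm{cl}(X)$, and $X$ is round in every contraction of $M$.
* **(R2)** If $X$ is round and $Y$ is a flat not containing $X$, then $X\subseteq\mathrm{cl}(X-Y)$.

For $n\ge2$, let $\mathcal C_n$ be the class of matroids with no round minor of rank at least $n$. This class is closed under taking minors and adding loops. We use the case of two cocircuits in the main theorem of [4].

**Theorem 2.1 (Geelen and Kabell).** *For every $s\ge2$ there is an integer $n\ge2$ such that every member of $\mathcal E_s$ of rank at least $n$ has two disjoint cocircuits. Consequently $\mathcal E_s\subseteq\mathcal C_n$.*

A *cell* is a maximal round set that has positive rank. Cells are flats by (R1). If $r(M)\ge1$, then every round set lies in a cell, so the cells cover $E(M)$. If $M\in\mathcal C_n$, every cell has rank less than $n$. Define the *weight* of $M$ by
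$$w(M)=\sum_{A\text{ a cell of }M}4^{r(A)}.$$

**Lemma 2.2.** *For every flat $Y$,*
$$\sum_{\text{cells }A\subseteq Y}2^{r(A)}\le 2^{r(Y)}.$$
*In particular, $Y$ contains at most $2^{r(Y)}$ cells, and these contribute at most $4^{r(Y)}$ to $w(M)$.*

*Proof.* If $Y$ is round, any cell contained in $Y$ equals $Y$. Otherwise $Y$ is the union of two proper subflats. Each cell in $Y$ lies in one of them, and the inequality follows by induction on $r(Y)$. ∎

In the language of [5, Section 5], the cells form a $4$-minimal cover of the round sets. Lemma 2.2 is the analogue of [5, Lemma 5.4].

We repeatedly use the following consequence of Chebyshev's inequality.

* **(P)** If $T\ge1$, a sum of independent indicator variables with mean at least $4T$ is at least $T$ with probability at least $1/2$.

Indeed, if the mean is $\mu\ge 4T$, the failure probability is at most $\mu/(3\mu/4)^2\le4/9$.

## 3. The closure lemma

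A *flag* of a rank-$r$ matroid is a chain of flats $F_0\subset F_1\subset\dots\subset F_r$ with $r(F_i)=i$. Its *layer at level $i$* is $X_i=F_i-F_{i-1}$, for $1\le i\le r$. We will show that, in $\mathcal C_n$, few layers of a flag can have large rank.

Call a sequence of elements *fresh* if, for each term $x$, the set of preceding terms is the union of two sets neither of which spans $x$. The first lemma is in the spirit of the skew Bollobás set-pair inequality.

**Lemma 3.1.** *A fresh sequence in a rank-$n$ matroid has fewer than $9^n$ terms.*

*Proof.* We read the sequence while maintaining a list of ordered pairs of flats. Initially the list consists of $(\mathrm{cl}(\varnothing),\mathrm{cl}(\varnothing))$. On reading $x$, replace each listed pair $(P_1,P_2)$ satisfying $x\notin P_1\cup P_2$ by the two pairs
$$(\mathrm{cl}(P_1+x),P_2)\quad\text{and}\quad(P_1,\mathrm{cl}(P_2+x)).$$

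By induction, whenever two flats $H_1,H_2$ cover the terms read so far, some listed pair has $P_1\subseteq H_1$ and $P_2\subseteq H_2$. Freshness therefore forces at least one replacement at every step.

The sum of $3^{2n-r(P_1)-r(P_2)}$ over the list is a positive integer. It starts at $9^n$ and strictly decreases with each replacement. ∎

A set $X$ *links* two elements $a,b$ if $a\in\mathrm{cl}(X+b)$ and $b\in\mathrm{cl}(X+a)$.

**Lemma 3.2.** *Fix a flag of $M\in\mathcal C_n$, and let $S\subseteq F_j$ be an independent set of size $n$. Then some two distinct elements of $S$ are linked by fewer than $9^n$ of the layers $X_i$ with $i>j$.*

*Proof.* Let $r=r(M)$. Choose $Z_j$ disjoint from $S$ so that $S\cup Z_j$ is a basis of $F_j$. For $i=j+1,\dots,r$ we will choose $y_i\in X_i$ and put $Z_i=Z_{i-1}+y_i$. Write $M_i=M/Z_i$.

Whatever choices are made, $S$ is a basis of $M_i|F_i$. Also, since $y_i\notin F_{i-1}$,
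$$M_i|F_{i-1}=M_{i-1}|F_{i-1}.\tag{1}$$

We simultaneously build sequences $W_i$ of elements of $F_i$, with $W_i$ fresh in $M_i$. Let $W_j$ be any ordering of $S$. Call step $i$ *successful* if there are $y,z\in X_i$ such that $W_{i-1}$ followed by $z$ is fresh in $M_{i-1}/y$. In that case take $y_i=y$ and append $z$. Otherwise choose $y_i$ arbitrarily and put $W_i=W_{i-1}$, which stays fresh by (1). By Lemma 3.1, fewer than $9^n$ steps are successful.

The matroid $M_r|W_r$ has rank $n$, so it is not round. It is therefore the union of two of its hyperplanes, $H_1$ and $H_2$. Choose $a\in S-H_1$ and $b\in S-H_2$. Then $a\in H_2$, $b\in H_1$ and $a\ne b$. It suffices to show that step $i$ is successful whenever $X_i$ links $a,b$.

Fix such an $i>j$. Put $N=M_{i-1}$, $P_1=H_1\cap W_{i-1}$ and $P_2=H_2\cap W_{i-1}$. In $N/P_1$ the element $b$ is a loop, so $X_i$ spans $a$. By (1), $a$ is not a loop of $N/P_1$. The set $F_{i-1}$ is a flat of $N/P_1$ that contains $a$ and avoids $X_i$. Hence the elements of $X_i$ are nonloops of $N/P_1$, and none is parallel to $a$. It follows that $X_i$ meets at least two parallel classes of $N/P_1$. By symmetry, the same holds in $N/P_2$.

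Given two partitions of a set, each with at least two classes, some pair of elements is separated by both. To see this, take a pair separated by the first partition. If the pair lies in one class of the second, then any element outside that class is separated by both partitions from one member of the pair.

Thus there are $y,z\in X_i$ that are nonparallel in both $N/P_1$ and $N/P_2$. Neither $P_1$ nor $P_2$ spans $z$ in $N/y$, and $P_1\cup P_2=W_{i-1}$. So step $i$ is successful. ∎

A level $l$ is a *pivot* of a set $X$ if $F_l\subseteq\mathrm{cl}(F_{l-1}\cup X)$. Enlarging a set preserves its pivots. The sequence $r(X\cup F_l)$ stays constant at pivots and increases by one at other levels. Therefore
$$X\text{ has exactly }\sqcap(X,F_l)\text{ pivots in }\{1,\dots,l\}.\tag{2}$$
In particular, $X$ has $r(X)$ pivots in total.

If $x\in X_l$, the flats $\mathrm{cl}(F_i+x)$ form a flag of $M/x$ once the repetition at level $l$ is removed. We keep the names of the other levels. For $i\ne l$, the new layer at level $i$ contains $X_i$; for $i<l$ this follows from the exchange property. Every pivot of a set, other than $l$, remains a pivot.

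**Lemma 3.3.** *Fix a flag of $M\in\mathcal C_n$. Let $I,J$ be disjoint sets of levels such that, for every $i\in I$, the layer $X_i$ has at least $n$ pivots in $J$. Then $|I|\le9^n|J|$.*

*Proof.* We use induction on $r(M)$, and may assume $I\ne\varnothing$. If some level lies outside $I\cup J$, contract an element of its layer and apply induction. So assume that $I\cup J$ contains every level. Let $j=\min I$. All levels below $j$ then belong to $J$.

Since $X_j$ has at least $n$ pivots, it contains an independent set of size $n$. Lemma 3.2 gives an independent pair $\{a,b\}\subseteq X_j$ linked by fewer than $9^n$ higher layers. Let $I'$ be the set of those $i\in I-\{j\}$ for which $X_i$ does not link $a,b$. Then $|I|\le|I'|+9^n$.

We claim that, for $i\in I'$,
$$\sqcap(X_i,F_j)-\sqcap(X_i,\{a,b\})\ \ge\ \sqcap(X_i,F_{j-1}).\tag{3}$$
By symmetry, suppose $b\notin\mathrm{cl}(X_i+a)$. Then $\sqcap(X_i,\{a,b\})=\sqcap(X_i,\{a\})$. If this is zero, (3) is clear. Otherwise it equals one and $a\in\mathrm{cl}(X_i)$. Then $j$ is a pivot of $X_i$, and (3) follows from (2).

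Now contract $a$ and then $b$. The first contraction removes level $j$. In $M/a$, the element $b$ is a nonloop lying in $F_j=\mathrm{cl}(F_{j-1}+a)$. So the second contraction removes a level $l<j$, and $l\in J$.

In the resulting flag, the remaining levels below $j$ lead up to the flat $F_j$. By (2), the number of pivots of $X_i$ among these levels is
$$\sqcap_{M/\{a,b\}}(X_i,F_j)=\sqcap_M(X_i,F_j)-\sqcap_M(X_i,\{a,b\}).$$
By (3), each $X_i$ with $i\in I'$ has at least as many pivots below $j$ as before. It also keeps its pivots above $j$. Hence the new layer at level $i$ has at least $n$ pivots in $J-\{l\}$. Induction gives $|I'|\le9^n(|J|-1)$, as required. ∎

For the rest of this section and the next, put $t=32n\,9^n+1$. Call a flat $Y$ *tame* if every parallel class of $M/Y$ has rank less than $t$ **in $M$**. Equivalently,
$$r_M\big(\mathrm{cl}(Y+e)-Y\big)<t\quad\text{for every }e\notin Y.$$
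The next statement is a matroid counterpart of the closure lemmas used for sparse graphs, as in [2].

**Lemma 3.4 (closure lemma).** *If $M\in\mathcal C_n$, then every $Z\subseteq E(M)$ is contained in a tame flat of rank at most $2r(Z)$.*

*Proof.* Start with a flag of $M|\mathrm{cl}(Z)$. While its top flat is not tame, extend the flag by a layer of rank at least $t$. This ends with a tame flat $Y$, of rank $\rho$ say, and a flag of $M|Y$ with at least $\rho-r(Z)$ layers of rank at least $t$.

Put each level in $J$ independently with probability $p=1/(8\cdot9^n)$. Let $I$ be the set of levels $i\notin J$ such that $X_i$ has at least $n$ pivots in $J$.

If $r(X_i)\ge t$, then $X_i$ has at least $t-1=4n/p$ pivots other than $i$. By (P), $\Pr(i\in I)\ge(1-p)/2\ge1/4$. Taking expectations in Lemma 3.3 gives
$$\frac{\rho-r(Z)}4\le 9^np\rho=\frac\rho8 .$$
Hence $\rho\le2r(Z)$. ∎

## 4. The weight is linear in the rank

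**Theorem 4.1.** *For every $n\ge2$ there is $\lambda_n\ge1$ such that $w(M)\le\lambda_n r(M)$ for all $M\in\mathcal C_n$.*

*Proof.* Rank-zero matroids have weight zero. It therefore suffices to bound $\lambda=w(M)/r(M)$ when $M\in\mathcal C_n$ has positive rank and no minor of positive rank has a larger ratio.

Suppose that $\lambda$ is sufficiently large in terms of $n$. In particular $r(M)\ge2$, since rank-one matroids have weight $4$. Put
$$T=2^t,\qquad \Delta=\lceil\lambda/4^n\rceil .$$

**Claim 1.** *For every nonloop $e$ there is a set $\mathcal N(e)$ of $\Delta$ cells such that every tame flat containing at least $T$ members of $\mathcal N(e)$ contains $e$.*

*Proof.* By (R1), we can assign each cell of $M$ to one cell of $M/e$ containing it. For a cell $D$ of $M/e$, let $\mathcal A_D$ be the set of cells assigned to it, and put $j_D=r_{M/e}(D)$. Then $D$ is a flat of $M$ containing $e$, and $r_M(D)=j_D+1\le n$. By the choice of $M$,
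$$\sum_D\Big(\sum_{A\in\mathcal A_D}4^{r(A)}-4^{j_D}\Big)=w(M)-w(M/e)\ge\lambda .$$
Each term of the outer sum is at most $4^n$ by Lemma 2.2. We may therefore select $\Delta$ cells $D$ whose terms are positive.

For each selected $D$, some $G_D\in\mathcal A_D$ has rank at least $j_D$. Otherwise Lemma 2.2 would give
$$\sum_{A\in\mathcal A_D}4^{r(A)}\le2^{j_D-1}\cdot2^{j_D+1}=4^{j_D}.$$
Let $\mathcal N(e)$ consist of these $\Delta$ distinct cells $G_D$.

Suppose that $e\notin G_D$. Then $r(G_D)=j_D$. Since the term for $D$ is positive, $\mathcal A_D$ has another member $G'_D$. No cell contains another, so
$$\mathrm{cl}(G_D+e)=D=\mathrm{cl}(G_D\cup G'_D).\tag{4}$$

Now let $Y$ be a tame flat with $e\notin Y$, and put $P=\mathrm{cl}(Y+e)-Y$. If $G_D\subseteq Y$, then $e\notin G_D$. By (4), $G'_D$ is then contained in $\mathrm{cl}(Y+e)$ but not in $Y$. By (R2), $G'_D\subseteq\mathrm{cl}(P)$. The cells $G'_D$ are distinct and $r(P)<t$. So Lemma 2.2 shows that fewer than $T$ of the cells $G_D$ lie in $Y$. ∎

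For each set $\mathcal S$ of cells, use Lemma 3.4 to fix a tame flat $Y(\mathcal S)$ that contains all of them and has rank at most $2n|\mathcal S|$. We will use the following observation twice.

> $(*)$ Let $\mathcal S$ be a random set of cells. If each element of a set $X$ lies in $Y(\mathcal S)$ with probability at least $1/2$, then $r(X)\le4n\,\mathbb E|\mathcal S|$.

Indeed, a basis $B$ of $X$ satisfies $|B|/2\le\mathbb E|B\cap Y(\mathcal S)|\le 2n\,\mathbb E|\mathcal S|$.

Define three constants, depending only on $n$, by
$$\beta=\frac1{32n^2\,4^nT},\qquad \eta=(1-\exp(-\beta))^{nT},\qquad m=\lceil4T/\eta\rceil .$$
Put $u=\lfloor\Delta/(2nT)\rfloor$. As $\lambda$ is large, we may assume that
$$u\ge\frac{\Delta}{4nT},\qquad\Delta\ge8T,\qquad\Delta>m+2^{32nTm}.$$

**Claim 2.** *For every nonloop $e$ there are distinct cells $G_1,\dots,G_m\in\mathcal N(e)$, a basis $B_i$ of each $G_i$, and sets*
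$$\mathcal U_{i,x}\subseteq\mathcal N(x)\qquad(1\le i\le m,\ x\in B_i)$$
*that are pairwise disjoint and each have size $Tu$.*

*Proof.* Suppose the choices have been made for all indices less than $i$. Let $\mathcal U$ be the union of the sets $\mathcal U_{i',x}$ chosen so far, so $|\mathcal U|\le m\Delta$. Call a nonloop $x$ *bad* if $|\mathcal N(x)\cap\mathcal U|\ge\Delta/2$. Let $L$ be the flat spanned by the bad elements.

Put each member of $\mathcal U$ in $\mathcal S$ independently with probability $8T/\Delta$. By (P) and Claim 1, each bad element lies in $Y(\mathcal S)$ with probability at least $1/2$. Since $\mathbb E|\mathcal S|\le8Tm$, observation $(*)$ gives $r(L)\le32nTm$.

By Lemma 2.2 and the lower bound on $\Delta$, there is a cell $G_i\in\mathcal N(e)$ that has not yet been chosen and is not contained in $L$. By (R2), it has a basis $B_i$ disjoint from $L$. For each $x\in B_i$ we then have $|\mathcal N(x)-\mathcal U|>\Delta/2$. Since $|B_i|Tu\le\Delta/2$, the sets $\mathcal U_{i,x}$ can be chosen greedily. ∎

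To finish, put every cell of $M$ in $\mathcal S$ independently with probability $p=1/(8n\lambda)$. Then
$$pu\ge\beta\qquad\text{and}\qquad\mathbb E|\mathcal S|\le p\,w(M)=\frac{r(M)}{8n}.$$

Fix a nonloop $e$ and apply Claim 2. Let $\Omega_i$ be the event that $|\mathcal S\cap\mathcal U_{i,x}|\ge T$ for every $x\in B_i$. Split each $\mathcal U_{i,x}$ into $T$ blocks of size $u$. Each block meets $\mathcal S$ with probability at least $1-\exp(-\beta)$, independently of the others. Hence $\Pr(\Omega_i)\ge\eta$.

The events $\Omega_1,\dots,\Omega_m$ depend on disjoint sets of cells, so they are independent. By (P), at least $T$ of them occur with probability at least $1/2$.

If $\Omega_i$ occurs, Claim 1 gives $B_i\subseteq Y(\mathcal S)$, and hence $G_i\subseteq Y(\mathcal S)$. If at least $T$ of the events occur, a second application of Claim 1 gives $e\in Y(\mathcal S)$.

Thus every nonloop lies in $Y(\mathcal S)$ with probability at least $1/2$. Now $(*)$ gives $r(M)\le r(M)/2$, a contradiction. ∎

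## 5. Short circuits

The next lemma plays the role that Haussler's packing lemma plays in [1], but it needs no representation. The sampling step is related to Katz and Trevisan's argument for locally decodable codes [8].

**Lemma 5.1.** *Let $\gamma_n=2n(4\lambda_n)^n$. Every $M\in\mathcal C_n$ with $r(M^*)\ge1$ has a circuit of size at most $\gamma_n|E(M)|/r(M^*)$.*

*Proof.* Let $B$ be a basis, let $X=E(M)-B$, and let $m=|X|=r(M^*)$. Form a random set $R\subseteq X$ by including each element independently with probability $p=1/(4\lambda_n)$. For $Z\subseteq B$, define
$$\nu(Z)=\mathbb E\big[\,|R\cup Z|-r(R\cup Z)\,\big].$$
Then $\nu\ge0$ and $\nu(B)=pm$.

Starting with $Z=B$, repeatedly remove an element whose removal decreases $\nu$ by at least $1/2$. When no such element remains, $|B-Z|\le2pm$. Moreover, every $z\in Z$ satisfies
$$\Pr\big(z\text{ lies in a circuit of }M|(R\cup Z)\big)=\nu(Z)-\nu(Z-\{z\})<\tfrac12.\tag{5}$$

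Put $N=M/Z$. Its rank is at most $2pm$, so $w(N)\le m/2$ by Theorem 4.1. Let $\mathcal Q$ be a maximal collection of pairwise disjoint circuits of $N$, each contained in $X$ and of size at most $n$. Let $X'$ be the set of elements of $X$ that these circuits leave uncovered.

The set $X'$ contains no loop of $N$, so it is covered by the cells of $N$. Each cell has rank less than $n$, so by maximality of $\mathcal Q$ it meets $X'$ in an independent set. Hence $|X'|\le w(N)\le m/2$, and therefore
$$|\mathcal Q|\ge \frac m{2n}.$$

For each $Q\in\mathcal Q$, choose $Z_Q\subseteq Z$ such that $Q\cup Z_Q$ is a circuit of $M$. The events $Q\subseteq R$ are independent, and each has probability at least $p^n$. If $z\in Z$ belongs to $h$ of the sets $Z_Q$, then (5) gives $1-(1-p^n)^h<1/2$, so $h<p^{-n}$. Thus
$$\sum_{Q\in\mathcal Q}|Z_Q|\le p^{-n}r(M).$$
Some circuit $Q\cup Z_Q$ therefore has size at most
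$$n+2np^{-n}\,\frac{r(M)}m\ \le\ \gamma_n\frac{|E(M)|}m.\qquad ∎$$

## 6. Proofs of the main results

Given $s$, choose $n$ as in Theorem 2.1.

**Proof of Theorem 1.4.** The cells cover $E(M)$ and have rank less than $n$. By Theorem 4.1 there are at most $\lambda_nr(M)$ of them. This proves (1), and (2) is Lemma 5.1. ∎

**Proof of Theorem 1.1.** We have $M,M^*\in\mathcal C_n$. Assign each element to one cell containing it. This partitions $E(M)$ into sets $E_1,\dots,E_h$, each of rank less than $n$. Choose a basis $B_i$ of each $E_i$, and put $X=B_1\cup\dots\cup B_h$. Then $X$ spans $M$, and
$$|X|\le w(M)\le\lambda_nr(M).$$

The matroid $(M|X)^*$ is a minor of $M^*$, so it belongs to $\mathcal C_n$. Its dual has rank $r(M)\ge1$. By Lemma 5.1 it has a circuit $D$ with $|D|\le\gamma_n\lambda_n$.

Now $D$ is a cocircuit of the spanning restriction $M|X$. So $H=\mathrm{cl}_M(X-D)$ is a hyperplane of $M$. It contains every $E_i$ for which $B_i\cap D=\varnothing$. The sets $B_i$ are disjoint, so the cocircuit $E(M)-H$ lies in the union of at most $|D|$ of the sets $E_i$. Its rank is therefore at most $n\gamma_n\lambda_n$. ∎

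**Proof of Corollary 1.2.** Take $k=c+2$, with $c$ from Theorem 1.1. A $k$-connected matroid with at least $2k$ elements is vertically $k$-connected and has no circuit of size less than $k$. So under either hypothesis, $M$ is vertically $k$-connected and $r(M)\ge k-1>c$.

Suppose that $M,M^*\in\mathcal E_s$, and let $C$ be a cocircuit of rank at most $c$. Neither $C$ nor $E(M)-C$ is spanning, yet
$$r(C)+r(E(M)-C)-r(M)=r(C)-1<k-1.$$
This is a contradiction. ∎

**Proof of Corollary 1.3.** Let $M$ be a nonempty cosimple matroid with none of the four listed minors, and put $s=t+3$. Then $M^*$ is simple, has positive rank, and has no $U_{2,t+2}$-minor.

Both $U_{s,2s}$ and $B(K_s)$ have a $U_{2,t+2}$-minor. For $B(K_s)$, contract a tree on $s-1$ of the vertices and keep only the $s-1$ edges at the remaining vertex. Since $U_{s,2s}$ is self-dual, it follows that $M,M^*\in\mathcal E_s$.

By Theorem 1.1, $M^*$ has a cocircuit $C$ with $r_{M^*}(C)\le c$. A simple matroid of rank at most $c$ with no $U_{2,t+2}$-minor has at most $(t+1)^c$ elements. This follows by contracting an element, simplifying, and using induction. So $C$ is a circuit of $M$ of size at most $(t+1)^c$, and we may take $g=(t+1)^c+1$. ∎

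### Two further consequences

**Large corank.** If $M\in\mathcal E_s$ is nonempty and $r(M^*)\ge r(M)$, then Theorem 1.4(2) gives a circuit of size at most $2c$. So for $k$-connected matroids whose corank is at least their rank, the dual outcomes in Corollary 1.2 are unnecessary. This is the version of [6, Conjecture 1.6] for Tutte connectivity.

**Growth rates.** Let $\mathcal M$ be a minor-closed class that omits some graphic matroid, some bicircular matroid, and some $U_{a+1,b}$. Then $\mathcal M\subseteq\mathcal E_s$ for some $s$. In a member of $\mathcal M$, a flat of rank $j>a$ is covered by at most $\binom{b-1}{a}^{j-a}$ sets of rank at most $a$ [5, Theorem 2.1]. By Theorem 1.4(1), every $M\in\mathcal M$ of positive rank is therefore covered by $O(r(M))$ sets of rank at most $a$. This is the linear case of Geelen's Growth Rate Conjecture [5, Conjecture 1.2]. We do not address its quadratic case.

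## References

1. J. Davies, M. Hatzel, K. Knauer, R. McCarty and T. Ueckerdt, *Girth in GF(q)-representable matroids*, arXiv:2504.21797.
2. P. G. Drange et al., *Kernelization and sparseness: the case of dominating set*, STACS 2016.
3. J. Geelen, B. Gerards and G. Whittle, *The highly connected matroids in minor-closed classes*, Ann. Comb. 19 (2015), 107–123.
4. J. Geelen and K. Kabell, *The Erdős–Pósa property for matroid circuits*, J. Combin. Theory Ser. B 99 (2009), 407–419.
5. J. Geelen and P. Nelson, *Projective geometries in exponentially dense matroids. I*, arXiv:1209.1496.
6. J. Geelen and P. Nelson, *The structure of matroids with a spanning clique or projective geometry*, arXiv:1602.05132.
7. J. Geelen and G. Whittle, *Cliques in dense GF(q)-representable matroids*, J. Combin. Theory Ser. B 87 (2003), 264–269.
8. J. Katz and L. Trevisan, *On the efficiency of local decoding procedures for error-correcting codes*, STOC 2000.
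9. W. Mader, *Homomorphieeigenschaften und mittlere Kantendichte von Graphen*, Math. Ann. 174 (1967), 265–268.
10. P. Nelson, *Projective geometries in exponentially dense matroids. II*, arXiv:1306.0244.
11. J. Oxley, *Matroid Theory*, second edition, Oxford University Press, 2011.
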